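# A Kazhdan group mapping onto every alternating group, and cubic expanders from all finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a discrete group with property (T) that maps onto Alt(n) and Sym(n) for every n. We also show that every non-abelian finite simple group has two generators, one an involution, such that the resulting cubic Cayley graphs form an expander family. These results answer two questions of Breuillard and Lubotzky.

## 1. Introduction

Throughout, simple groups are non-abelian, and a *Kazhdan group* is a discrete group with property (T). A finite graph is an *ε-expander* if every set $Y$ containing at most half of the vertices has at least $\varepsilon|Y|$ neighbours outside $Y$.

There are $k$ and $\varepsilon>0$ such that every finite simple group has an ε-expander Cayley graph on at most $k$ generators. This is due to Kassabov, Lubotzky and Nikolov [K1, K2, KLN, Lu, Ni] and, for the Suzuki groups, to Breuillard, Green and Tao [BGT]. Breuillard and Lubotzky [BL, Problems 3.1] ask for two strengthenings.

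**(a)** "Is there a discrete group with property (T) which is mapped onto all finite simple groups of large rank? or on all Alt(n)?"

**(b)** Can the number of generators be reduced to two? They single out Alt(n) as the case of special interest.

### Previous results

To my knowledge, the best results on (a) are the following.

- Ershov, Jaikin-Zapirain and Kassabov [EJK, §9] constructed a Kazhdan group mapping onto all finite simple groups of Lie type of rank at least 2. For the family of all alternating groups they obtained only the weaker property (τ).
- Kazhdan groups with *infinitely many* alternating quotients are known. The first was $\mathrm{Aut}(F_5)$, by Gilman [Gi] and Kaluba, Nowak and Ozawa [KNO].
- Caprace and Kassabov [CK] obtained degrees such as $(p^{3\ell}-p^3)/\ell$, for a fixed large prime $p$ and all odd primes $\ell$. Bartholdi and Kassabov [BK] obtained the degrees $p^4-1$ for all primes $p\ge13$ (see [AT, Theorem 3.1]), and also large powers of alternating groups.

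For (b), Breuillard, Green, Guralnick and Tao [BGGT] proved that two generators suffice in bounded rank. Becker and Breuillard [BB] recently sharpened this. In unbounded rank, Caprace and Kassabov [CK] found two-generator expanders of degree 4 for the groups $\mathrm{Alt}(p^7-1)$.

### New results

**Theorem A.** *There is a Kazhdan group that maps onto* Alt(n) *and onto* Sym(n) *for every $n$.*

**Corollary.** *There is a word-hyperbolic Kazhdan group that maps onto every finite simple group other than those of Lie type and rank one.*

Some exclusion is necessary, since no Kazhdan group maps onto infinitely many groups $\mathrm{PSL}_2(q)$; see [BL, §3.1].

**Theorem B.** *There is $\varepsilon>0$ such that every finite simple group $G$ has generators $a,b$ with $a^2=1$ for which the cubic graph $\mathrm{Cay}(G,\{a,b,b^{-1}\})$ is an ε-expander.*

Both the number of generators and the degree in Theorem B are optimal. The proof of Theorem A uses neither the classification of finite simple groups nor character estimates. It therefore also gives a short new proof of Kassabov's theorem [K2].

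### Method

Nikolov [Ni] proved that a quasisimple classical group is a product of boundedly many conjugates of a subgroup of type $A$. His device is to multiply unboundedly many root elements into four fixed elements $w_j$. These are arranged so that a given root subgroup commutes with all but one constituent of $w_j$. A commutator then isolates that constituent.

We use his theorem in Lemma 4.2, and both of our proofs have a step resembling this device. For Theorem A, we pack arbitrarily many logic gates into eight fixed finite groups and recover the gates by commutators. The freedom to choose each gate separately lets us prescribe the size of an orbit digit by digit. For Theorem B, we pack an entire expanding set into one involution, recover it by short words, and finish with a bounded product decomposition.

Property (T) comes from the angle method of Dymara and Januszkiewicz [DJ]. Our gates generalize the polynomial transvections to which [CK] applies that method. The spacing of the constituents in Theorem B goes back to B. H. and H. Neumann [NN].

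## 2. Circuits and property (T)

Subgroups $H,K$ of a group are *α-orthogonal* if the following holds in every unitary representation of $\langle H,K\rangle$ without nonzero invariant vectors: $|\langle\xi,\xi'\rangle|\le\alpha$ for all unit vectors $\xi$ fixed by $K$ and $\xi'$ fixed by $H$. Commuting subgroups are 0-orthogonal.

**Angle criterion** ([EJ]; also [K3, Theorem 1.2]). *A group generated by $r\ge2$ finite subgroups that are pairwise α-orthogonal, for some $\alpha<1/(r-1)$, has property (T).*

Fix a set $I$ of $r\ge 2$ *colours* and a number $0<\theta<(r-1)^{-2}$. For each $i\in I$ fix a finite prime field $F_i$ with $|F_i|\ge1/\theta$, and a set $R(i)\subseteq I\setminus\{i\}$. Assume that
$$j\in R(i)\ \Longrightarrow\ i\notin R(j). \tag{1}$$
We call these data a *scheme*.

Put $W_i=\prod_{j\in R(i)}F_j$. Call $E\subseteq W_i$ *thick* if every axis-parallel line $L$ either misses $E$ or satisfies $|L\setminus E|\le\theta|L|$. Define
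$$\Xi_i=\{(E,z):E\subseteq W_i\text{ thick},\ z\in W_i\},\qquad \Xi_i^+=\{(E,z)\in\Xi_i:z\in E\}.$$
Let $H_i$ be the finite additive group of all functions $\Xi_i\to F_i$ that vanish outside $\Xi_i^+$.

A *circuit* is a finite set of *cells*. Each cell $c$ has a colour $i$, a thick set $E_c\subseteq W_i$, and one *input cell* of each colour $j\in R(i)$. A *configuration* $\omega$ assigns a value $\omega_c\in F_i$ to each cell $c$ of colour $i$.

Write $\omega[c]=(E_c,z)\in\Xi_i$, where $z$ lists the values of the inputs of $c$. The cell is *enabled* at $\omega$ if $z\in E_c$, and *disabled* otherwise.

An element $h\in H_i$ acts on configurations by
$$\omega_c\longmapsto\omega_c+h(\omega[c])\qquad\text{simultaneously for all cells $c$ of colour }i,$$
leaving the other cells unchanged. This is a group action because $i\notin R(i)$. Disabled cells never change. An enabled cell of colour $i$ can be given any prescribed value by a suitable $h\in H_i$.

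**Proposition 2.1.** *Take any family of circuits over a fixed scheme. Let $\Gamma$ be the group generated by the $H_i$, acting on the disjoint union of their configuration sets. Then $\Gamma$ has property (T).*

We first prove a lemma about translates.

**Lemma 2.2.** *Let $\ell$ be prime, let $g$ be a nonconstant function on $\mathbb F_\ell$, and let $B,S\subseteq\mathbb F_\ell$. If the translates $g(\,\cdot-s)$, $s\in S$, all agree outside $B$, then $|S|\le\max(1,|B|)$.*

*Proof.* Assume $|S|\ge2$. Let $Y$ be a nonempty level set of $g$, and let $Y'$ be its complement, which is also nonempty. The hypothesis gives $(Y+S)\cap(Y'+S)\subseteq B$.

If one sumset is all of $\mathbb F_\ell$, the intersection is the other sumset, and so has at least $|S|$ elements. Otherwise, by the Cauchy–Davenport theorem, its size is at least
$$(|Y|+|S|-1)+(|Y'|+|S|-1)-\ell=2|S|-2\ge|S|.\qquad\square$$

*Proof of Proposition 2.1.* We use the same letters for the $H_i$ and their images in $\Gamma$. By the angle criterion, it suffices to show that $H=H_i$ and $K=H_j$ are $\sqrt\theta$-orthogonal for $i\ne j$. If $j\notin R(i)$ and $i\notin R(j)$, they commute. So assume $j\in R(i)$. Then $i\notin R(j)$ by (1).

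For $h\in H$ and $k\in K$, the conjugate $h^k=k^{-1}hk$ changes only cells of colour $i$. To such a cell $c$ it adds $h((k\omega)[c])$. This increment does not depend on the values of the cells of colour $i$. Hence the conjugates $H^k$ generate a finite $F_i$-vector space $A$, which is normal in $\langle H,K\rangle$.

For a configuration $\omega$ of any circuit in the family, and a cell $c$ of colour $i$ in that circuit, the map
$$e_{\omega,c}(a)=(a\omega)_c-\omega_c$$
is a linear functional on $A$. These functionals have trivial common kernel, so they span the dual space $A^*$.

**Claim.** *A nonzero $\lambda\in A^*$ vanishes on $H^k$ for at most a proportion $\theta$ of the elements $k\in H_j$.*

Write $\lambda=\sum_t\alpha_te_{\omega_t,c_t}$ as a finite sum. Let $c'_t$ be the input of $c_t$ of colour $j$, and put $\eta_t=\omega_t[c'_t]\in\Xi_j$. Let $T$ be the permutation of $\Xi_i$ that fixes $E$ and adds 1 to the $j$-coordinate of $z$. Then
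$$(k\omega_t)[c_t]=T^{k(\eta_t)}\big(\omega_t[c_t]\big).$$
For $\eta\in\Xi_j$, define $g_\eta:\Xi_i\to F_i$ by $g_\eta=\sum_{t:\eta_t=\eta}\alpha_t\mathbf 1_{\omega_t[c_t]}$. We obtain
$$\lambda(h^k)=\sum_{\zeta\in\Xi_i}h(\zeta)f_k(\zeta),\qquad\text{where } f_k=\sum_{\eta\in\Xi_j}g_\eta\circ T^{-k(\eta)}.$$
Thus $\lambda$ vanishes on $H^k$ exactly when $f_k$ vanishes on $\Xi_i^+$.

Suppose first that, for every $\eta\in\Xi_j^+$, the function $g_\eta$ is constant on each $T$-orbit meeting $\Xi_i^+$. Since $k$ vanishes outside $\Xi_j^+$, the restriction of $f_k$ to $\Xi_i^+$ is independent of $k$. So $\lambda$ vanishes on all of the $H^k$ or on none. As $\lambda\neq0$, it vanishes on none.

Otherwise there are $\eta\in\Xi_j^+$ and a $T$-orbit $L\cong F_j$ meeting $\Xi_i^+$ such that $g_\eta$ is nonconstant on $L$. By thickness, $|L\setminus\Xi_i^+|\le\theta|F_j|$. Fix all values of $k$ except $s=k(\eta)$, which ranges freely over $F_j$. The vanishing of $f_k$ on $\Xi_i^+$ prescribes the restriction of $g_\eta\circ T^{-s}$ to $L\cap\Xi_i^+$. By Lemma 2.2, at most $\max(1,\theta|F_j|)=\theta|F_j|$ values of $s$ satisfy this condition. The claim follows.

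Now take a unitary representation of $\langle H,K\rangle$ without nonzero invariant vectors, and a $K$-fixed unit vector $\xi$. Identify $A^*$ with the character group of $A$, and decompose $\xi=\sum_\lambda\xi_\lambda$ accordingly. Since $A$ is normal, $\xi_0$ is fixed by both $A$ and $K$. Hence $\xi_0=0$.

Let $P_H$ be the orthogonal projection onto the $H$-fixed vectors. As $\xi$ is $K$-fixed, for every $k$ we have
$$\|P_H\xi\|^2=\|P_{H^k}\xi\|^2=\sum_{\lambda:\ \lambda(H^k)=0}\|\xi_\lambda\|^2.$$
Averaging over $k$ and using the claim gives $\|P_H\xi\|^2\le\theta$, as required. ∎

## 3. Proof of Theorem A

### 3.1 The circuits

Put $p=103$ and $\theta=1/50$, and let $Q\ge50p^2$ be a prime. We use the eight colours $\{u,v,y\}\sqcup\mathbb Z/5$. Colour $y$ has field $\mathbb F_Q$, and all other colours have field $\mathbb F_p$. Set
$$R(u)=\{v\},\quad R(v)=\{1\},\quad R(y)=\{u\},\quad R(k)=\{u,y,k+1,k+2\}\quad(k\in\mathbb Z/5).$$
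Condition (1) holds and $\theta<7^{-2}$. So this is a scheme, and it depends only on $Q$.

Let $m$ be a positive multiple of 10. For each even $l\in\{2,4,\dots,m\}$ choose a set $D_l\subseteq\mathbb F_Q$ with $|D_l|\le Q/50$.

The associated circuit has cells $u,v,y,x_1,\dots,x_m$. The first three have the colours with the same names, and $x_j$ has colour $j\bmod5$. We use the same letter for a cell and its value. The following table gives the inputs and the sets $E_c$, with subscripts read modulo $m$.

| Cell | Inputs | Disabled exactly when |
|---|---|---|
| $u$ | $v$ | $v=0$ |
| $v$ | $x_1$ | $x_1=0$ |
| $y$ | $u$ | $u=0$ |
| $x_j$, $j$ even | $u,y,x_{j+1},x_{j+2}$ | $u=0$ |
| $x_j$, $j$ odd | $u,y,x_{j+1},x_{j+2}$ | $u=0$, and (α) or (β) holds |

The two conditions in the last row are:

- (α) $x_{j+1}=1$ and $y\in D_{j+1}$;
- (β) $j<m-1$ and $x_{j+1}=x_{j+2}=0$.

Consider an axis-parallel line that is not entirely disabled. If it is in the $y$-direction, it has at most $Q/50$ disabled points. In any other direction it has at most $2\le p/50$. Hence all the sets $E_c$ are thick.

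Let $\Gamma_Q$ be the group of Proposition 2.1 for the family of all these circuits, with $Q$ fixed and $m$ and $(D_l)$ varying. It has property (T).

Fix one circuit. Its configuration set $X$ has $Qp^{m+2}$ elements. For even $l$ put
$$Z_l=\{u=v=x_1=\dots=x_{l-1}=0,\ \ x_l=1,\ \ y\in D_l\}.$$

At a point of $Z_l$, the cells $u,v,y$ and all $x_j$ with $j$ even are disabled. The cell $x_{l-1}$ is disabled by (α), and the cells $x_j$ with $j\le l-3$ odd are disabled by (β). So no cell occurring in the definition of $Z_l$ can change, and $Z_l$ is $\Gamma_Q$-invariant.

The sets $Z_l$ are pairwise disjoint. Therefore $\Omega=X\setminus\bigcup_lZ_l$ is invariant, and
$$|\Omega|=Qp^{m+2}-\sum_{l\text{ even}}|D_l|\,p^{m-l}. \tag{2}$$

### 3.2 The action on Ω

**Proposition 3.1.** *The image $G$ of $\Gamma_Q$ in $\mathrm{Sym}(\Omega)$ is $\mathrm{Alt}(\Omega)$.*

*Proof.* The group $G$ is generated by elements of odd order, so $G\le\mathrm{Alt}(\Omega)$. Put
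$$F=\{u=2,\ v=1,\ y=0\}\subseteq\Omega.$$

**Step 1: every orbit in Ω meets $F$.** If $x_1\ne0$, we can use $H_v,H_u,H_y$ in turn to set $v=1$, $u=2$ and $y=0$. So it suffices to reach a point with $x_1\ne0$. If $u\ne0$, the cell $x_1$ is enabled. If $v\ne0$, we can first make $u\neq0$.

Suppose then that $u=v=x_1=0$. Let $l$ be the least index with $x_l\ne0$, taking $l=m+1$ if there is none. Let $j$ be the largest odd number less than $l$, so that $l\in\{j+1,j+2\}$.

Condition (α) fails for $x_j$, because our point is not in $Z_{j+1}$. Condition (β) fails, because either $j=m-1$ or one of $x_{j+1},x_{j+2}$ is nonzero. Thus $x_j$ is enabled. Making it nonzero decreases $l$ and leaves $u$ and $v$ unchanged. Repeating this, we reach $l=1$.

**Step 2: isolating the gates.** For $c\in\{1,2\}$ let $P_c=\{u=c,\ y=0\}\subseteq\Omega$. Let $B_c$ be the group of permutations $\beta$ of $\mathbb F_p^m$ with the following property: $G$ contains the permutation that acts as $(v,x)\mapsto(v,\beta x)$ on $P_c$ and trivially elsewhere. We show that $B=B_c$ contains $\mathrm{Alt}(\mathbb F_p^m)$.

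For a function $f$ independent of $x_j$, let $\tau_j(f)$ be the permutation of $\mathbb F_p^m$ that adds $f(x)$ to $x_j$. All cells $x_j$ are enabled on $P_c$, and all have $u$ and $y$ among their inputs. So for every $k\in\mathbb Z/5$ and every $\psi:\mathbb F_p^2\to\mathbb F_p$, the group $B$ contains
$$w_k(\psi)=\prod_{j\equiv k\ (\mathrm{mod}\ 5)}\tau_j\big(\psi(x_{j+1},x_{j+2})\big).$$

Among the cells $x_j$, only $x_{m-1}$ is enabled when all its inputs are zero. Its thick set therefore differs from those of all the others. Using a function $h$ supported on pairs $(E_{x_{m-1}},z)$, we get $\tau_{m-1}(1)\in B$.

The translation $\tau=\tau_{j+1}(1)$ commutes with every constituent of $w=w_j(\psi)$ except the one at $j$. Hence
$$w^{-1}\tau^{-1}w\tau=\tau_j\big(\psi(x_{j+1}+1,x_{j+2})-\psi(x_{j+1},x_{j+2})\big). \tag{3}$$

Taking $\psi(s,t)=s$ and going around the cycle shows that $\tau_j(1)\in B$ for all $j$. Taking $\psi(s,t)=s(s-1)/2$ and $\psi(s,t)=ts(s-1)/2$ then gives
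$$\tau_j(x_{j+1})\in B,\qquad\tau_j(x_{j+1}x_{j+2})\in B\qquad(j\in\mathbb Z/m).$$
The transvections $\tau_j(x_{j+1})$, $j\in\mathbb Z/m$, generate $\mathrm{SL}_m(p)$. So $B$ contains the 2-transitive group $\mathrm{ASL}_m(p)$. Conjugating by even permutations of the coordinates gives $\tau_1(x_2x_d)\in B$ for all $d\ge3$.

Suppose that $\tau_1(f)\in B$, where $f$ depends only on $x_3,\dots,x_m$. Conjugation by $\mathrm{SL}_2(p)$ on the first two coordinates gives $\tau_2(f)\in B$. A commutator of this element with $\tau_1(x_2x_d)$ is $\tau_1(fx_d)$. By induction on monomials and additivity in $f$, we get $\tau_1(f)\in B$ for every function $f$ of $x_3,\dots,x_m$.

Take $f$ to be the indicator function of $x_3=\dots=x_m=0$. The support of $\tau_1(f)$ is the coordinate plane $\langle e_1,e_2\rangle$, and a conjugate of it in $B$ has support $\langle e_3,e_4\rangle$. These supports meet in exactly one point, so the commutator of the two elements is a 3-cycle. A primitive group containing a 3-cycle contains the alternating group. Hence $B\ge\mathrm{Alt}(\mathbb F_p^m)$.

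**Step 3: $G$ contains $\mathrm{Alt}(F)$.** Let $g\in H_u$ add 1 to $u$ when $v=1$, and do nothing otherwise. It does not change $x$, and $gP_1\cap P_2=F$.

Let $\beta,\beta'\in\mathrm{Alt}(\mathbb F_p^m)$. By Step 2, $G$ contains an element that applies $\beta$ to $x$ on $gP_1$ and is trivial elsewhere. It also contains an element that applies $\beta'$ to $x$ on $P_2$ and is trivial elsewhere. Their commutator acts as $[\beta,\beta']$ on $F$ and trivially elsewhere. Since $\mathrm{Alt}(F)$ is perfect, it lies in $G$.

**Step 4: conclusion.** Let $C\supseteq F$ be a maximal subset of Ω with $\mathrm{Alt}(C)\le G$. The alternating groups of two intersecting sets of size at least 3 generate the alternating group of their union. So every $g\in G$ with $gC\cap C\ne\emptyset$ preserves $C$. We apply this to the generators in turn.

- The groups $H_k$, $k\in\mathbb Z/5$, preserve $F$, and hence preserve $C$.
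- The group $H_v$ fixes the points of $F$ with $x_1=0$, so it preserves $C$. Applying it to a point of $F$ with $x_1\neq0$ shows that $C$ contains a point with $v=0$.
- The group $H_u$ fixes that point, so it preserves $C$. Applying it to a point of $F$ shows that $C$ contains a point with $u=0$.
- The group $H_y$ fixes that point, so it preserves $C$.

Thus $C$ is $G$-invariant. By Step 1, $C=\Omega$. ∎

### 3.3 Every degree occurs

Put $\delta=1/(50p^4)$. Let $z$ be an integer with
$$0\le z\le\delta Qp^{m+2}=Qp^{m-2}/50.$$
Choose $|D_2|=\lfloor z/p^{m-2}\rfloor\le Q/50$. Let $|D_4|,\dots,|D_m|$ be the digits of the remainder in base $p^2$. These are less than $p^2\le Q/50$. By (2), $|\Omega|=Qp^{m+2}-z$. So $\Gamma_Q$ maps onto Alt(n) whenever
$$(1-\delta)Qp^{m+2}\le n\le Qp^{m+2} \tag{4}$$
for some positive multiple $m$ of 10.

By the prime number theorem, there is $t_0\ge50p^2$ such that $[t,(1+\delta)t]$ contains a prime for every $t\ge t_0$. Given $n\ge t_0p^{12}$, choose a positive multiple $m$ of 10 such that $t=n/p^{m+2}$ lies in $[t_0,p^{10}t_0)$. Any prime $Q\in[t,(1+\delta)t]$ satisfies (4), and $Q\le2p^{10}t_0$. Hence finitely many of the groups $\Gamma_Q$ account for all large $n$.

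For the symmetric groups, let $\sigma$ act on every circuit by $v\mapsto-v$. It normalizes the images of $H_u$ and $H_v$, and it commutes with the other generators. So $\Gamma_Q^+=\langle\Gamma_Q,\sigma\rangle$ contains $\Gamma_Q$ with index at most 2, and has property (T).

The element $\sigma$ fixes each $Z_l$ pointwise. On Ω it is a product of $51\,Qp^{m+1}$ transpositions, which is an odd number. Thus $\Gamma_Q^+$ maps onto $\mathrm{Sym}(\Omega)$.

Finite groups have property (T), and so do finite direct products of Kazhdan groups. Take the direct product of the finitely many groups $\Gamma_Q$ and $\Gamma_Q^+$ used above and of the groups Alt(n) and Sym(n) with $n<t_0p^{12}$. This proves Theorem A. ∎

*Proof of the Corollary.* Take the direct product of the group in Theorem A, the group of [EJK, §9], the sporadic groups and the Tits group. By the classification, this Kazhdan group has all the required quotients. Every Kazhdan group is a quotient of a finitely presented one [Sh]. Every finitely presented Kazhdan group is a quotient of a hyperbolic Kazhdan group [BO, Corollary 1.2]. ∎

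## 4. Proof of Theorem B

Let $S,T$ be subsets of a finite group $G$. Say that $S$ *controls* $T$ with constant $C$ if
$$\max_{t\in T}\|t\xi-\xi\|\le C\max_{s\in S}\|s\xi-\xi\|$$
for every vector $\xi$ in every unitary representation of $G$. Below, "controls" and "bounded" always refer to absolute constants.

Control is transitive and passes to quotients. A set controls all words of bounded length in its elements and their inverses. Sets of bounded size give a family of expander Cayley graphs if and only if they control their groups; see [KLN].

### 4.1 Spaces

We treat alternating and classical groups together. A *space* $V$ is one of the following:

- a finite set;
- a finite-dimensional vector space over a finite field;
- such a vector space with a nondegenerate alternating or hermitian form, or with a quadratic form whose polar form is nondegenerate.

Its *size* is its cardinality in the first case and its dimension otherwise. The symbol $\oplus$ means disjoint union, direct sum or orthogonal sum, respectively. Let $E$ be a point, a line or a hyperbolic plane, respectively. Every space has the form $E^n\oplus V'$ with $V'$ of size at most 2.

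Let $I(V)$ be the automorphism group of $V$, and let $G(V)$ be the corresponding group Alt, SL, Sp, SU or Ω. Then $G(V)$ is the kernel of a homomorphism $\chi$ from $I(V)$ to an abelian group. According to the case, $\chi$ is the sign, the determinant, the determinant together with the spinor norm, or the Dickson invariant.

Automorphisms of a summand are extended by the identity on the other summands, and $\chi$ is compatible with this extension. All values of $\chi$ are attained on any summand of size 2 that is a sum of copies of $E$.

For $V$ of large size, $G(V)$ is quasisimple. Every alternating group of large degree, and every finite simple group of Lie type of large rank, is the central quotient of some $G(V)$. Here we use $\Omega_{2n+1}(2^f)\cong\mathrm{Sp}_{2n}(2^f)$.

We use two standard facts about forms. One is Witt's extension theorem. The other is that a possibly degenerate formed space of dimension $s$ embeds isometrically in $E^s$.

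**Lemma 4.1.** *Let $V=A\oplus B\oplus C$, where $A$ has size $s$, and $B$ is a sum of copies of $E$ of total size at least $2s+2$. Then*
$$G(V)=G(B\oplus C)\,G(A\oplus B)\,G(B\oplus C).$$

*Proof.* Write $B=B'\oplus B''$, where both summands are sums of copies of $E$ and $B''$ has size 2. Put $W=B\oplus C$. Given $g\in G(V)$, we first find $h\in I(W)$ and $h'\in I(A\oplus B')$ with $h'hg\in I(W)$.

*Sets.* Choose $h$ moving $gA\setminus A$ into $B'$. Then choose $h'$ so that $h'hg$ is the identity on $A$.

*Spaces with a form.* Let $U$ be the projection of $gA$ to $W$. It embeds isometrically in $B'$, so Witt's theorem gives $h\in I(W)$ with $hU\subseteq B'$. Then $hgA\subseteq A\oplus B'$. Witt's theorem now gives $h'$ such that $h'hg$ is the identity on $A$. This element preserves $A^\perp=W$.

*Vector spaces.* Define $U$ in the same way. The subspace $W\cap gW$ has codimension at most $s$ in $W$, while $\dim U\le s$ and $\dim B'\ge2s$. So there is $C'\subseteq W\cap gW$ with $C'\cap U=0$ and $\dim C'=\dim W-\dim B'$. Choose $h\in\mathrm{GL}(W)$ with $hU\subseteq B'$ and $hC'=B''\oplus C$.

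Then $hgA\subseteq A\oplus B'$ and $hgW=Y\oplus B''\oplus C$, where $Y$ is a complement to $hgA$ in $A\oplus B'$. Choose $h'$ so that $h'hg$ is the identity on $A$ and $h'Y=B'$.

In all cases put $h''=h'hg$. Any $z,z'\in I(B'')$ commute with $h'$, so
$$g=(h^{-1}z)\,(h'^{-1}z')\,(z'^{-1}z^{-1}h'').$$
Choose $z,z'$ so that the first two factors lie in $\ker\chi$. Then the third does too. ∎

**Lemma 4.2.** *There is an absolute even constant $L$ with the following property. For all large $k$, the group $H=G(E^{5k})$ contains involutions $t_1,\dots,t_L$ such that the products $t_1t_2,\ t_3t_4,\ \dots,\ t_{L-1}t_L$ have order 5 and together control $H$.*

*Proof.* First, some set of bounded size controls $H$. For alternating groups this follows from Theorem A or [K2]. For $\mathrm{SL}_d(q)$ with $d\ge3$, it is Kassabov's theorem [K1]; see also [KLN]. Every other quasisimple classical group of large rank is a product of at most 200 conjugates of a quotient of such a group [Ni, Theorem 1]. This gives the remaining cases.

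Write $E^{5k}=V_0\oplus\dots\oplus V_4$ with $V_i=E^k$. The group Alt(5) permutes these blocks. It is perfect, so it lies in $H$. Let $w$ be the 5-cycle $V_i\to V_{i+1}$. Inside Alt(5), this element is a product of two involutions and is conjugate to its inverse. It therefore suffices to write every element of $H$ as a product of boundedly many conjugates of $w$. (Pairs may be repeated to make their number exactly $L/2$.)

Suppose $h\in G(V_0)$ commutes with $w$ modulo $Z(H)$. Both $h$ and $whw^{-1}$ are trivial on $V_2$, so they are equal. Hence $h\in G(V_0)\cap G(V_1)=1$. It follows that the class of $w$ in $H/Z(H)$ has at least $|G(V_0)|$ elements. By the order formulas, this is at least $|H|^c$ for an absolute constant $c>0$.

Liebeck and Shalev [LS3, Theorem 1.1] proved that a nontrivial conjugacy class $\mathcal C$ of a finite simple group $S$ satisfies $\mathcal C^M=S$ whenever $M\ge c'\log|S|/\log|\mathcal C|$, with $c'$ absolute. So every element of $H$ is a central element times a bounded product of conjugates of $w$.

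Central factors cancel in commutators. Hence every commutator in $H$ is a bounded product of conjugates of $w$. Finally, every element of a finite quasisimple group is a product of two commutators [LOST]. ∎

### 4.2 Large rank

**Proposition 4.3.** *There is an absolute constant $r$ such that, for every space $V$ of sufficiently large size, $G(V)$ is controlled by two elements $a,b$ with $a^2=b^r=1$.*

*Proof.* Take $L$ from Lemma 4.2. Put $d_i=10\cdot2^i$ for $0\le i\le L$, and $r=2d_L+11$. Write
$$V=V_*\oplus W,\qquad W=\bigoplus_{i\in\mathbb Z/r}V_i,\qquad V_i=E^k,$$
where $V_*$ has size at most $2r$. We may assume that $k\ge6r$ and that Lemma 4.2 applies.

**The generators.** Let $b$ shift $V_i$ to $V_{i+1}$ and fix $V_*$ pointwise. Since $r$ is odd, $b$ belongs to the perfect group $\mathrm{Alt}(r)$ of even block permutations. So $b\in G(V)$. Write ${}^jg=b^jgb^{-j}$.

Let $H=G(V_0\oplus\dots\oplus V_4)$, and take $t_1,\dots,t_L\in H$ from Lemma 4.2.

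Since $k\ge6r$, we can write $V_0=U_1\oplus U_2\oplus U_3\oplus U'$, with each $U_i$ identified with $V_*$. Let $t_0$ permute these four copies of $V_*$ as $(V_*\ U_1)(U_2\ U_3)$, and let it fix the other summands pointwise. A double transposition is a commutator in Sym(4), so $t_0\in G(V)$. If $V_*$ has size zero, then $t_0=1$.

Define
$$a=\prod_{l=0}^L{}^{d_l}t_l.$$
The constituents act on disjoint sets of summands, so $a^2=1$.

**Isolating the constituents.** For $1\le i<j\le L$, consider the conjugates
$$a_i={}^{-d_i}a=\prod_{l}{}^{d_l-d_i}t_l,\qquad a_j={}^{-d_j}a=\prod_{l'}{}^{d_{l'}-d_j}t_{l'}.$$
A constituent ${}^et_l$ acts within $V_e\oplus\dots\oplus V_{e+4}$, together with $V_*$ when $l=0$. All the positions $e$ that occur are multiples of 10 in the interval $(-d_L,d_L)$. By the choice of $r$, different positions involve disjoint sets of blocks of $W$.

A coincidence $d_l-d_i=d_{l'}-d_j$ means $2^l+2^j=2^{l'}+2^i$. Since $i\neq j$, this forces $l=i$ and $l'=j$. Consequently $a_ia_j$ is a product of the following commuting factors:

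- the element $t_it_j$;
- the element $({}^{d_0-d_i}t_0)({}^{d_0-d_j}t_0)$;
- the remaining constituents, each an involution.

The second factor permutes seven copies of $V_*$ as a 3-cycle times two transpositions, all disjoint. Its sixth power is therefore trivial, and
$$(a_ia_j)^6=(t_it_j)^6. \tag{5}$$

For $i$ odd and $j=i+1$, the right side of (5) equals $t_it_{i+1}$, since this element has order 5. The left side is a word of bounded length in $a,b$. By Lemma 4.2, the set $\{a,b\}$ controls $H$. It therefore controls every conjugate ${}^jH$.

**The product decomposition.** Put $W_j=V_j\oplus\dots\oplus V_{r-1}$. Then $G(W_{r-5})={}^{r-5}H$. For $0\le j<r-5$, apply Lemma 4.1 with $A=V_j$ and $B=V_{j+1}\oplus\dots\oplus V_{j+4}$. It gives
$$G(W_j)=G(W_{j+1})\cdot{}^jH\cdot G(W_{j+1}).$$
So $G(W)$ is a product of at most $2^r$ of the groups ${}^jH$. Thus $\{a,b\}$ controls $G(W)$. Since ${}^{d_0}t_0\in aG(W)$, it also controls $t_0$.

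Finally, put $B=V_1\oplus\dots\oplus V_4$. Then
$$G(V_*\oplus B)=t_0\,G(U_1\oplus B)\,t_0\subseteq t_0\,G(W)\,t_0.$$
Lemma 4.1 with $A=V_*$ gives $G(V)=G(W)\,t_0\,G(W)\,t_0\,G(W)$. Hence $\{a,b\}$ controls $G(V)$. ∎

### 4.3 The remaining groups

Proposition 4.3 passes to central quotients. By the classification, it remains to treat the groups of Lie type of rank at most some fixed $r_0$, and finitely many other groups. We use two known results.

1. In a finite simple group $G$, a random involution and a random element generate $G$ with probability tending to 1 as $|G|\to\infty$ (Liebeck and Shalev [LS1, LS2]).
2. For every $r_0$ and $\gamma>0$ there is $\varepsilon>0$ with the following property. In a finite simple group of Lie type $G(q)$ of rank at most $r_0$, all but $O_{r_0,\gamma}(q^\gamma)$ conjugacy classes of generating pairs give ε-expander Cayley graphs (Becker and Breuillard [BB, Theorem 1.2]).

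Let $i(G)$ be the number of involutions in $G=G(q)$. It is at least the least index of a proper subgroup. By [LaS], it is therefore at least $q^c$ for some $c=c(r_0)>0$.

For large $q$, the first result gives at least $i(G)|G|/2$ generating pairs $(a,b)$ with $a^2=1$. They fall into at least $q^c/2$ conjugacy classes. The second result, with $\gamma=c/2$, shows that one of these pairs gives an ε-expander once $q$ is large.

Only finitely many simple groups remain. Each is generated by an involution and one other element [Ki], so decreasing ε includes them.

A simple group is neither cyclic nor dihedral. Hence $a,b,b^{-1}$ are distinct and nontrivial in every case, and the Cayley graph is cubic. This proves Theorem B. ∎

**Remark.** The preprint [BB] is used only to make one generator an involution in bounded rank. Using [BGGT] in its place still gives two-generator expanders for all finite simple groups, and so still answers question (b).

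## References

[AT] V. Alekseev, A. Thom, *On non-isomorphic universal sofic groups*, arXiv:2406.06741.

[BB] O. Becker, E. Breuillard, *Uniform expansion in finite groups of Lie type*, arXiv:2608.00755.

[BGGT] E. Breuillard, B. Green, R. Guralnick, T. Tao, *Expansion in finite simple groups of Lie type*, J. Eur. Math. Soc. 17 (2015).

[BGT] E. Breuillard, B. Green, T. Tao, *Suzuki groups as expanders*, Groups Geom. Dyn. 5 (2011).

[BK] L. Bartholdi, M. Kassabov, *Groups with property (T) and many alternating group quotients*, Groups Geom. Dyn. 19 (2025), 647–660.

[BL] E. Breuillard, A. Lubotzky, *Expansion in simple groups*, in *Dynamics, Geometry, Number Theory*, Univ. of Chicago Press, 2022, 246–275; arXiv:1807.03879.

[BO] I. Belegradek, D. Osin, *Rips construction and Kazhdan property (T)*, Groups Geom. Dyn. 2 (2008).

[CK] P.-E. Caprace, M. Kassabov, *Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients*, arXiv:2210.00730.

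[DJ] J. Dymara, T. Januszkiewicz, *Cohomology of buildings and their automorphism groups*, Invent. Math. 150 (2002).

[EJ] M. Ershov, A. Jaikin-Zapirain, *Property (T) for noncommutative universal lattices*, Invent. Math. 179 (2010).

[EJK] M. Ershov, A. Jaikin-Zapirain, M. Kassabov, *Property (T) for groups graded by root systems*, Mem. Amer. Math. Soc. 249 (2017); arXiv:1102.0031.

[Gi] R. Gilman, *Finite quotients of the automorphism group of a free group*, Canad. J. Math. 29 (1977).

[K1] M. Kassabov, *Universal lattices and unbounded rank expanders*, Invent. Math. 170 (2007).

[K2] M. Kassabov, *Symmetric groups and expander graphs*, Invent. Math. 170 (2007), 327–354.

[K3] M. Kassabov, *Subspace arrangements and property T*, Groups Geom. Dyn. 5 (2011).

[Ki] C. S. H. King, *Generation of finite simple groups by an involution and an element of prime order*, J. Algebra 478 (2017).

[KLN] M. Kassabov, A. Lubotzky, N. Nikolov, *Finite simple groups as expanders*, Proc. Natl. Acad. Sci. USA 103 (2006).

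[KNO] M. Kaluba, P. W. Nowak, N. Ozawa, *Aut(F₅) has property (T)*, Math. Ann. 375 (2019).

[LaS] V. Landazuri, G. M. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[LOST] M. W. Liebeck, E. A. O'Brien, A. Shalev, P. H. Tiep, *Commutators in finite quasisimple groups*, Bull. London Math. Soc. 43 (2011).

[LS1] M. W. Liebeck, A. Shalev, *Classical groups, probabilistic methods, and the (2,3)-generation problem*, Ann. of Math. 144 (1996).

[LS2] M. W. Liebeck, A. Shalev, *Simple groups, probabilistic methods, and a conjecture of Kantor and Lubotzky*, J. Algebra 184 (1996).

[LS3] M. W. Liebeck, A. Shalev, *Diameters of finite simple groups: sharp bounds and applications*, Ann. of Math. 154 (2001).

[Lu] A. Lubotzky, *Finite simple groups of Lie type as expanders*, J. Eur. Math. Soc. 13 (2011), 1331–1341.

[Ni] N. Nikolov, *A product decomposition for the classical quasisimple groups*, J. Group Theory 10 (2007).

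[NN] B. H. Neumann, H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 34 (1959).

[Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).
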